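\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{subsection}
\newtheorem{theo}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fA}{\mathfrak A}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ord}{ord}
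\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[A mod $p$ theta lifting]{A theta lifting of irreducible admissible mod $p$ representations to supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\Q_p$, $D$ a central division algebra over $F$ of invariant $\pm d/h$, and $C$ an algebraically closed field of characteristic $p$. For $0<md<h$ and $n\ge m^2+2$ we construct a theta lifting from $C$-representations of $\GL_m(F)$ to $C$-representations of $\GL_n(D)$. It takes every irreducible admissible representation to an admissible supercuspidal one, and it is injective on isomorphism classes. So the supercuspidal representations of $\GL_n(D)$, which the classification of Abe, Henniart, Herzig and Vign\'eras leaves undetermined, contain a copy of the whole admissible dual of $\GL_m(F)$. The construction is local and works for all $p$ and $F$.
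\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The mod $p$ Langlands programme calls for an understanding of the representations of $p$-adic reductive groups in characteristic $p$, and of the ways to transfer them from one group to another. We fix a finite extension $F$ of $\Q_p$ and an algebraically closed field $C$ of characteristic $p$. Representations are smooth, on $C$-vector spaces unless we say otherwise. An irreducible admissible representation is \textbf{supercuspidal} if it is not a subquotient of a representation induced from an irreducible admissible representation of a proper Levi subgroup.

Abe, Henniart, Herzig and Vign\'eras \cite{AHHV} classified the irreducible admissible representations in terms of the supercuspidal ones, and proved that supercuspidal means supersingular. What remains is to construct supercuspidal representations and to see how many there are.

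\subsection{}
For $\GL_2(\Q_p)$ this was done by Breuil \cite{Br}. For $\GL_2(F)$ there are constructions by diagrams \cite{Pa,BP,She}, which use that the building is a tree. In higher rank, Herzig, Kozio\l{} and Vign\'eras \cite{HKV} proved that supercuspidal representations exist. They find them as subquotients of spaces of functions on compact quotients of the group; for $\GL_n(D)$ they use automorphic forms on unitary groups.

For complex representations, the theta correspondence \cite{Ho,Mi} is one of the main local methods of transfer; see \cite{Tr} for coefficients of characteristic $\ell\neq p$. Shin \cite{Shi} constructed Weil representations in characteristic $p$ from abelian varieties and $p$-divisible groups, and proposed to look for a mod $p$ theta correspondence. The closest result we know is due to Scholze \cite{Sc1} (see also \cite{HM}). His functor takes admissible representations of $\GL_h(F)$ to admissible representations of $D^\times$, for $D$ of invariant $1/h$. It does not match irreducible representations with irreducible ones, those of $D^\times$ being finite-dimensional.

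\subsection{}
In this paper we construct a mod $p$ theta lifting of irreducible representations, in a stable range. Let $D$ be a central division algebra over $F$ of invariant $\pm d/h$, with $d,h$ coprime positive integers. We fix positive integers $m,n$ with
\[
md<h,\qquad n\ge m^2+2,
\]
and put $H=\GL_m(F)$, $G=\GL_n(D)$. Let $q$ be the cardinality of the residue field of $F$, and $k$ the subfield of $C$ with $q^h$ elements. To each irreducible admissible representation $\tau$ of $H$ we attach a representation $\theta(\tau)$ of $G$.

\begin{theo}\label{T1}
Let $\tau$, $\tau'$ be irreducible admissible representations of $H$.

(i) $\theta(\tau)$ is irreducible, admissible and supercuspidal.

(ii) $\theta(\tau)\simeq\theta(\tau')$ if and only if $\tau\simeq\tau'$.

(iii) $\theta$ commutes with the action of $\Aut(C/k)$, and $\theta(\tau)$ has trivial central character if and only if $\tau$ has.
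\end{theo}

\subsection{}
There is no condition on $\tau$: it may be a character, a principal series, or any supercuspidal representation. Suppose for example that $D$ is neither $F$ nor a quaternion algebra, and that $n\ge6$. Then we can take $m=2$, and the whole admissible dual of $\GL_2(F)$, including the representations of \cite{Pa,BP,She}, embeds into the supercuspidal dual of $\GL_n(D)$. Lifting principal series gives the following.

\begin{theo}\label{T2}
The group $G$ has pairwise non-isomorphic supercuspidal representations $\pi_\mu$ with trivial central character, indexed by the $\mu\in(C^\times)^m$ with $\mu_1\cdots\mu_m=1$ and $\mu_i\ne\mu_{i+1}$ for $1\le i<m$. If $\pi_\mu$ is defined over a subfield $E$ of $C$, then the $\mu_i$ are algebraic over $E$.
\end{theo}

So over any $F$, including $\Q_p$, supercuspidal representations with fixed central character come in families with arbitrarily many parameters, as the group varies. Complex supercuspidal representations with fixed central character form a countable set.

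\subsection{}
The Weil representation $\omega$ of $G\times H$ that we use is the top local cohomology of the universal cover of a $p$-divisible group. We complete $\omega\otimes\tau$ for a metric which makes the Poincar\'e series $\sum_{\gamma\in H/J}\gamma u$ converge, for $J$ a compact open subgroup fixing $u$. These series form a representation $\Theta(\tau)$ of $G$, and $\theta(\tau)$ is a canonical subquotient of it.

\begin{theo}\label{T3}
If $\tau$ is admissible, so is $\Theta(\tau)$.
\end{theo}

To a subrepresentation $\pi$ of $\Theta(\tau)$ we attach a subrepresentation $\tau_\pi$ of $\tau$ (\ref{taupi}). We also define a class of \textbf{small} admissible representations of $G$, stable under subquotients and extensions (\ref{small}). The others are called \textbf{large}.

\begin{theo}\label{T4}
Let $\tau$ be admissible, and $\pi$ a subrepresentation of $\Theta(\tau)$. The following are equivalent: (i) $\pi$ is large; (ii) $\tau_\pi\neq0$; (iii) some vector of $\pi$ generates a large representation.
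\end{theo}

\subsection{}
Both theorems rest on a property of the Fargues--Fontaine curve. As $md<h$, any $m$ sections of a semistable bundle of slope $d/h$ which are independent over $F$ span a subbundle of rank $m$. This makes the moment map proper modulo $H$, in the manner of Kempf and Ness.

For Theorem \ref{T3} we use an analogue of Howe's lattice model. Deep congruence subgroups of $G$ act there through commuting functions, and we are reduced to a statement on Koszul complexes. We check it on valuation rings and descend with Bhatt's theorem on derived splinters \cite{Bh}; blow-ups are used in a similar way in \cite{MMRS}.

For Theorem \ref{T4} we use a mixed model, as in the classical stable range \cite{Li}. A unipotent radical acts there by $H$-invariant functions, and a diagonal matrix acts as Frobenius. Our notion of size is a microlocal one, close to the localization used in \cite{BHHMS}.

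\medskip\noindent\textbf{Remark}
The method needs $D\ne F$, so it says nothing about $\GL_n(F)$. We do not prove that $\Theta(\tau)$ itself is irreducible, and we do not describe the image of $\theta$.

\subsection{}
Chapter \ref{weil} introduces $\omega$, and Chapter \ref{moment} studies the moment map. The functor $\Theta$ is defined in Chapter \ref{series}. Theorem \ref{T3} is proved in Chapter \ref{adm}, Theorem \ref{T4} in Chapter \ref{sub}, and Theorems \ref{T1} and \ref{T2} in Chapter \ref{cons}.

\section{The Weil representation}\label{weil}

\subsection{}
Let $\fo$ be the ring of integers of $F$ and $\varpi$ a uniformizer. Put $L_0=\fo^m$ and $H_0=\GL_m(\fo)$. A lattice is an $\fo$-lattice in $F^m$. Group schemes and their rings of functions $\cO(\cdot)$ are over $k$. As $F$ has characteristic $0$, admissible representations are artinian and their subquotients are admissible.

By Dieudonn\'e theory there is a $p$-divisible group $\bG$ over $k$ with an action of $\fo$, of dimension $d$ and height $h[F:\Q_p]$, whose Frobenius endomorphism is $\varpi^d$. Its Cartier dual $\bG^\vee$ has Frobenius $q^h\varpi^{-d}$. Both are connected, and $\varpi$ has degree $q^h$ on both. Let $\tilde\bG=\varprojlim_p\bG$ be the universal cover and $T\subset\tilde\bG$ the Tate module. If the $z_i$ are coordinates on $\bG$, then $\cO(\tilde\bG)=k[[z_i^{1/p^\infty}]]$ and $T$ is defined by the ideal $(z_i)$. We have similarly $T^\vee\subset\tilde\bG^\vee$.

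The algebra $\End_\fo(\bG)\otimes\Q$ is $D$ or its opposite. In both cases we can identify $G$ with the group of $F$-linear automorphisms of $\tilde\bG^n$. We put $\fg=\End_\fo(\bG^n)$ and $K_r=1+p^r\fg$; the group $K_r$ is uniform for $r\ge2$.

\subsection{}
Put
\[
X=\Hom_F(F^m,\tilde\bG^n),\qquad Y=F^m\otimes_F(\tilde\bG^\vee)^n .
\]
Each is a product of $n$ \textbf{rows}. The group $G\times H$ acts on both, preserving the Weil pairing $\langle\,,\rangle:X\times Y\to\hat{\mathbb G}_m$. For a lattice $L$, the subgroups $X_L=\Hom_\fo(L,T^n)$ and $Y_L=L\otimes_\fo(T^\vee)^n$ are the annihilators of each other.

Call a closed subgroup scheme $\Lambda$ of $X$ \textbf{compact open} if it lies between $p^aX_{L_0}$ and $p^{-a}X_{L_0}$ for some $a$. Then $\cO(X/\Lambda)$ is a complete regular local ring. Let $\omega^\Lambda$ be its top local cohomology, and put
\[
\omega=\bigcup_\Lambda\omega^\Lambda .
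\]
For $\Lambda\subset\Lambda'$ let $\omega(\Lambda'/\Lambda)$ be the part of $\omega^\Lambda$ killed by the ideal of $\Lambda'/\Lambda$. It is the tensor product of $\cO(\Lambda'/\Lambda)$ with a line, the socle of $\omega^{\Lambda'}$. These finite-dimensional spaces exhaust $\omega$, so $\omega$ is a smooth $k$-representation of $G\times H$. It is a Schr\"odinger model for a Weil representation of the kind introduced in \cite{Shi}.

The ring $\cO(X)$ acts on $\omega$ by multiplication. The ring $\cO(Y)$ acts by translation: its quotient $\cO(\Lambda^\perp)$ is the algebra of distributions on $X/\Lambda$, which acts on $\cO(X/\Lambda)$, hence on $\omega^\Lambda$. The subalgebra $\cO(\Lambda^\perp/\Lambda'^\perp)$, dual to $\cO(\Lambda'/\Lambda)$, acts on $\omega(\Lambda'/\Lambda)$ by the regular representation.

\subsection{}\label{models}
For $0<b<n$ write $X=X_1\times X_2$ and $Y=Y_1\times Y_2$, separating the first $b$ rows from the others. Let $P_b\subset G$ be the stabilizer of $X_2$. We identify its unipotent radical with $N_b=\Hom_F(\tilde\bG^b,\tilde\bG^{n-b})$, letting $\alpha$ act by $(x_1,x_2)\mapsto(x_1,x_2-\alpha x_1)$. Put $Z_b=X_1\times Y_2$ and $R_b=\cO(Z_b)$. Then $\omega$ is an $R_b$-module, in which every vector is killed by an open ideal. The group $H$ and the Levi subgroup of $P_b$ act semilinearly.

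\begin{lem}
(i) Let $\Gamma$ run through the products of a compact open subgroup of $X_1$ and one of $Y_2$. Then $\omega$ is a union of subspaces $\omega_\Gamma$, where $\omega_\Gamma$ is an injective hull of $k$ over $\cO(Z_b/\Gamma)$, and $\omega_{\Gamma_0}=\cO(Z_b/\Gamma_0)\otimes_{\cO(Z_b/\Gamma)}\omega_\Gamma$ for $\Gamma_0\subset\Gamma$. An element $\alpha\in N_b$ acts as the function $\langle\alpha x,y\rangle\in R_b$.

(ii) For any lattice $L$, $\omega$ is an injective hull of $k$ over $S_L=\cO(X/X_L\times Y/Y_L)$. For $\Lambda\subset X_L\subset\Lambda'$, the part killed by the ideal of $\Lambda'/X_L\times\Lambda^\perp/Y_L$ is $\omega(\Lambda'/\Lambda)$. For $a\ge1$ and $\alpha\in p^a\fg$, the element $(1+\alpha)^{-1}$ acts on $\omega(p^{-a}X_L/p^aX_L)$ as the function $\langle\alpha x,y\rangle$.
\end{lem}

\begin{proof}
(i) Take $\Lambda=\Lambda_1\times\Lambda_2$ inside $\Lambda'=\Lambda'_1\times\Lambda'_2$, and put $\Gamma=\Lambda_1\times\Lambda_2'^\perp$, $\Gamma'=\Lambda'_1\times\Lambda_2^\perp$. For a finite connected commutative group scheme $B$, the module $\cO(B)$ is free of rank one over $\cO(B^\vee)$. So $\omega(\Lambda'/\Lambda)$ is free of rank one over the Gorenstein local ring $\cO(\Gamma'/\Gamma)$. The union over $\Gamma'$, for fixed $\Gamma$, is an injective hull $\omega_\Gamma$.

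For the tensor product formula it suffices that the socle of $\omega_\Gamma$ generate the free module attached to $\Gamma_0\subset\Gamma$. In the first $b$ rows it is a constant function. In the others it spans the socle of some $\cO(B)$. The integral of $B$ is non-degenerate, hence non-zero on the socle, so the socle generates $\cO(B)$ over the local ring $\cO(B^\vee)$.

The element $\alpha$ translates functions by $\alpha x_1$. By the definition of Cartier duality, translation by a point is the action of the corresponding character of the dual group.

(ii) Translations by $X_L$ commute with functions on $X/X_L$, so $S_L$ acts. The socle of $\omega(\Lambda'/\Lambda)$ is that of $\cO(\Lambda'/X_L)$, a line. Also $\omega(\Lambda'/\Lambda)$ is a module over $\cO(\Lambda'/X_L\times\Lambda^\perp/Y_L)$ of the same dimension as that ring, so it is the injective hull of $k$ over it. Now take the union. The last assertion is proved as in (i), since $\alpha x$ is a point of $X_L/p^aX_L$ depending only on $x$ modulo $X_L$.
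\end{proof}

\subsection{}\label{module}
Let $R=R_b=k[[z_i^{1/p^\infty}]]$, where the $z_i$ are coordinates on the copies of $\bG$ and $\bG^\vee$. Write $\fm$ for the ideal $(z_i)$, and $\ord f$ for the least total degree of a monomial of $f$. The element $\phi=\mathrm{diag}(\varpi^{-d}1_b,\,q^h\varpi^{-d}1_{n-b})$ of $G$ acts on $R$ by $f\mapsto f^{q^h}$.

\begin{lem}
Let $W$ be a $k$-vector space.

(i) If $u\in\omega\otimes W$ is non-zero, then $\inf\{\ord f\mid fu=0\}>0$.

(ii) If $\fb\subset R$ is a finitely generated open ideal and $f\notin\fb$, there is $u\in\omega$ with $\fb u=0$ and $fu\ne0$.

(iii) Any $R$-submodule of $\omega\otimes W$ stable under $\phi^{-1}$ has the form $\omega\otimes W'$.
\end{lem}

\begin{proof}
By \ref{models}, $\omega$ is the union of injective hulls $\omega_j$ over the rings $k[[z_i^{q^{-hj}}]]$, and $\phi^{-1}\omega_j=\omega_{j+1}$. Matlis duality over one of these rings gives (ii). Let $s_j$ span the socle of $\omega_j$. Its annihilator in $R$ is $(z_i^{q^{-hj}})$, and $Rs_j$ is the part of $\omega$ killed by that ideal. If $u\in\omega_j\otimes W$ is non-zero, then $Ru$ contains some $s_j\otimes w\neq0$, whence (i).

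For (iii) we use stability under $\phi$ as well; this is what ``stable'' will always mean for the cyclic group generated by $\phi^{-1}$. A non-zero stable submodule contains $s_j\otimes w$ for one $j$, hence for all $j\in\Z$, hence contains $\omega\otimes w$. Apply this in $\omega\otimes(W/W')$, where $\omega\otimes W'$ is the largest subspace of that form in the submodule.
\end{proof}

\subsection{}\label{points}
More generally, let $Z=X_1\times Y_2$, where $X_1$ consists of some rows of $X$ and $Y_2$ of some rows of $Y$. We allow $Z=X\times Y$. Put $R=\cO(Z)$, with $\fm$ and $\ord$ as above.

A \textbf{point} of $Z$ is a multiplicative semivaluation $v:R\to[0,\infty]$ with $v(\fm)>0$. Here $v$ of an ideal is the infimum over its elements. Each point comes from some $(x,y)\in Z(\Omega^\circ)$, with $\Omega$ a complete algebraically closed valued field. For $c>0$, the points with $v(\fm)\ge c$ form a compact space for pointwise convergence.

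For $a\in\Z$, let $I_L^a\subset R$ be the ideal of the image of $p^{-a}(X_L\times Y_L)$ in $Z$. It is open and finitely generated, and $\gamma I^a_L=I^a_{\gamma L}$ for $\gamma\in H$. For some integer $e_0$ we have
\begin{equation}\label{box}
(I_L^a)^{e_0}\subset I_L^{a+1}\subset(I_L^a)^2,\qquad I^a_{L''}\subset I^a_L+I^a_{L'}\ \text{ if }L\cap L'\subset L''\subset L+L'.
\end{equation}

\begin{lem}
Let $\fb$ be a finitely generated open ideal and $j\ge1$. If $v(f)\ge(j+\dim Z)\,v(\fb)$ at all points $v$, then $f\in\fb^j$.
\end{lem}

\begin{proof}
Changing $f$ and generators of $\fb$ by elements of high order, we may assume that they lie in a regular local ring $k[[z_i^{1/p^r}]]$. There $f$ is integral over $\fb^{j+\dim Z}$, and the conclusion is the Brian\c con--Skoda theorem \cite{LS}.
\end{proof}

\subsection{}\label{building}
Let $\cB$ be the extended building of $H$. Its simplices are the chains of lattices $L_1\subsetneq\dots\subsetneq L_i\subset\varpi^{-1}L_1$, and its dimension is $m$. The group $H$ has finitely many orbits of simplices, with compact open stabilizers. Let $\dist(L,L')$ be the least $\rho\ge0$ with $p^\rho L\subset L'\subset p^{-\rho}L$.

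The full subcomplex on an interval $\{L\mid L'\subset L\subset L''\}$ is contractible. Indeed the maps $L\mapsto L\cap\varpi^{-i}L'$ are simplicial and consecutive ones are homotopic; the one for $i=0$ is constant, and those for large $i$ are the identity. So $\cB$ is contractible too.

\section{The moment map}\label{moment}

\subsection{}\label{curve}
Let $Z$ be as in \ref{points}, with $b\geq1$ rows of $X$ and $b'\geq1$ rows of $Y$. Put $\fn=\Hom_\fo(\bG^b,\bG^{b'})$ and $N=\fn\otimes\Q$. The map $\alpha\mapsto\langle\alpha x,y\rangle$ gives a homomorphism $k[N]\to R^H$. We put $t_\alpha=\langle\alpha x,y\rangle-1$. Then $t_{p\alpha}=t_\alpha^p$, and $t_\alpha\in I^0_L$ for all $L$ if $\alpha\in\fn$.

For a perfectoid space $\Sigma$ over $k$, let $\mathcal X_\Sigma$ be the Fargues--Fontaine curve for $F$. Let $\cE=\cO(d/h)$, and let $\cL$ be the pullback of $\cO(1)$ from the curve for $\Q_p$. Dieudonn\'e theory identifies $\tilde\bG(\Sigma)$ with $H^0(\cE)$ and $\tilde\bG^\vee(\Sigma)$ with $H^0(\cE^\vee\otimes\cL)$, and the Weil pairing with evaluation followed by the trace (\cite[\S\S4, 5]{SW}, \cite[II.2]{FS}). So a $\Sigma$-point of $Z$ is a pair of maps
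\[
\cE^{b'}\otimes\cL^{-1}\xrightarrow{\ y\ }\cO^m\xrightarrow{\ x\ }\cE^b .
\]
The bundle $\mathcal Hom(\cE^{b'},\cE^b)$ is trivial and dual to $N\otimes_F\cO$. Hence a continuous character $N\to\hat{\mathbb G}_m(\cO^+(\Sigma))$ is the same as a map $\Phi:\cE^{b'}\otimes\cL^{-1}\to\cE^b$. The character attached to $(x,y)$ corresponds to $\Phi=xy$.

We use the classification of bundles over a geometric point \cite{FF}, and two facts about families. The map $|\mathcal X_\Sigma|\to|\Sigma|$ is closed \cite[II.1.21]{FS}. The locus in $\Sigma$ where a vector bundle is fibrewise trivial is open, and over it the trivializations form a pro-\'etale torsor (\cite{KL}, \cite[II.2.19, II.2.20]{FS}).

\begin{lem}
Let $(x,y)\in Z(\Omega^\circ)$, with $x:F^m\to\tilde\bG^b(\Omega^\circ)$ injective. Then $x$ embeds $\cO^m$ as a subbundle of $\cE^b$. If moreover $y\ne0$, then $t_\alpha(x,y)\ne0$ for some $\alpha\in\fn$.
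\end{lem}

\begin{proof}
The image of $x$ has non-negative slopes. Its saturation has degree at most $md/h<1$, because $\cE^b$ is semistable. So the image is saturated and all its slopes are zero: it is a trivial subbundle. Its sections contain $F^m$, so it has rank $m$. In particular $xy\neq0$ if $y\ne0$.
\end{proof}

\subsection{}\label{KN}
Here is the form of properness that we need.

\begin{prop}
There is an integer $c_0$ with the following property. Let $v$ be a point, $j\in\Z$ and $0<\lambda<\infty$. If $v(t_\alpha)\ge\lambda$ for all $\alpha\in p^{2j}\fn$, then $v(I_L^{j+c_0})\ge\lambda$ for some lattice $L$.
\end{prop}

\begin{proof}
Let $v$ come from $(x,y)$. Rescaling $v$ and multiplying $(x,y)$ by $p^j$, we may assume $\lambda=1$ and $j=0$. For an element of a product of copies of $\tilde\bG(\Omega^\circ)$ or $\tilde\bG^\vee(\Omega^\circ)$, let $v$ denote the least valuation of its coordinates.

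Suppose first that $x$ is injective. Then $L=\{\ell\in F^m\mid v(x(\ell))\ge1\}$ is an $\fo$-module which spans $F^m$ and contains no line, so it is a lattice. We may assume $L=L_0$ and $y\ne0$. Let $i$ be the least integer with $v(p^iy)\ge1$. The pair $(x,p^iy)$ lies in the set of $(x',y')$ such that
\[
1\le v(x'(\ell))\le e_0\ \text{ for all }\ell\in L_0-\varpi L_0,\qquad 1\le v(y')\le e_0 .
\]
This is a compact set of points. On it the continuous function $\min_{\alpha\in\fn}v(t_\alpha)$ is finite by \ref{curve} Lemma, hence bounded. Its value at $(x,p^iy)$ is at least $p^i$. So $i$ is at most a constant $c_0\ge0$, and $v(I_L^{c_0})\ge1$.

In general write $F^m=W\oplus\ker x$. The $t_\alpha(x,y)$ depend only on the components in $W$. The first case, with $\dim W$ in place of $m$, gives a lattice in $W$, and we add to it a sufficiently big lattice in $\ker x$.
\end{proof}

\subsection{}\label{chart}
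Until the end of this chapter $Z=Z_1$, so that $b=1$, $b'=n-1\ge2m$ and $N=N_1$. We show that $k[N]$ generates the invariant functions on a suitable open set.

\begin{prop}
There are $Q_0,\dots,Q_s$ in the augmentation ideal of $k[\fn]$ with the following properties, where $\fa=(Q_0,\dots,Q_s)R$.

(i) $Q_1,\dots,Q_s$ generate an open ideal of $k[[\fn]]$, and there is a point $v_0$ of $Z$ with $v_0(Q_0)<v_0(Q_l)$ for all $l\ge1$.

(ii) There are an affinoid perfectoid space $\Sigma$ with pseudo-uniformizer $Q_0$, on which $|Q_l|\le|Q_0|$ and $k[N][1/Q_0]$ has dense image in $\cO(\Sigma)$, a pro-\'etale $H$-torsor $\tilde\Sigma\to\Sigma$, and an $H$-equivariant map $\tilde\Sigma\to Z$ compatible with $k[N]$. Its image contains every point with $v(\fa)=v(Q_0)<\infty$.
\end{prop}

\begin{proof}
The bundle $\cE^\vee\otimes\cL$ is the direct image of a line bundle of positive degree on an unramified cover, and the zeros of a section of that line bundle can be prescribed. So $\cE^\vee\otimes\cL$ has two sections without common zero. Hence there is $(x_0,y_0)\in Z(\Omega^\circ)$ with $x_0$ injective and $y_0$ a surjection of bundles. Let $v_0$ be the corresponding point.

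Let $t_1,t_2,\dots\in k[\fn]$ be the $t_\alpha$ for $\alpha$ in a $\Z_p$-basis, with $v_0(t_1)$ minimal. Consider the points of $Z$ with $v(t_1)=1$ and $v(t_i)\ge1/2$ for all $i$. Let $B$ be the completion of $k[N][1/t_1]$ for the supremum seminorm over these points. It is a perfect uniform Tate ring, so $\Sigma_0=\mathrm{Spa}(B,B^\circ)$ is perfectoid. Let $\Phi$ be the map on $\mathcal X_{\Sigma_0}$ given by the tautological character of $N$. A Gauss norm of a section over $B$ is the supremum of its Gauss norms at our points, and there $\Phi$ factors through $\cO^m$. So $\bigwedge^{m+1}\Phi=0$.

Call a point of $\Sigma_0$ good if, on its fibre, $\Phi$ has constant rank $m$ and trivial image. By the facts recalled in \ref{curve} the good locus is open, and over it the image of $\Phi$ is a vector bundle. Being good depends only on the rank one generization of the point, so it is an open condition on the Berkovich spectrum of $B$. It holds at $v_0$ by \ref{curve} Lemma.

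We can therefore find finitely many $f_l,g_l\in k[N]$ with $v_0(f_l)>v_0(g_l)$, such that the inequalities $v(f_l)\ge v(g_l)$ imply goodness. We include the pairs $(t_i^2,t_1)$ among them. Put $Q_0=t_1\prod g_l$. For the other $Q_l$ take the $Q_0f_l/g_l$, together with high powers of the $t_i$. Raise them all to the same power of $p$, so that they lie in $k[\fn]$. Then (i) holds.

Let $\Sigma\subset\Sigma_0$ be the rational subset $|Q_l|\le|Q_0|$, and $\tilde\Sigma$ the torsor of trivializations of the image of $\Phi$. Over $\Sigma$, such a trivialization is the same as a factorization $\Phi=xy$ through $\cO^m$. This gives (ii).
\end{proof}

The proposition remains true if all the $Q_l$ are raised to the same power of $p$.

\subsection{}\label{approx}
A \textbf{family of level $a$} consists of elements $g_L\in R/I^a_L$, one for each lattice, such that $\gamma g_L=g_{\gamma L}$ for $\gamma\in H$ and $g_L\equiv g_{L'}$ modulo $I^a_L+I^a_{L'}$. By \eqref{box} it is enough to check the congruence for adjacent $L,L'$. We lift each $g_L$ to $R$.

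\begin{prop}
Let $c\ge1$ be an integer. For $a$ large enough and any family of level $a$, there are $j\ge1$ and $A\in k[N]$ with the following property. For each integer $\nu\ge1$ there is $g\in R$ such that, for all points $v$ and lattices $L$,
\begin{align}
v(g-g_L)&\ge\min\big(v(I_L^a),\ c\,v(\fa),\ \nu\,v(\fm)\big),\label{ap1}\\
v(Q_0^jg-A)&\ge\min\big((j+c-1)v(\fa),\ \nu\,v(\fm)\big).\label{ap2}
\end{align}
\end{prop}

\begin{proof}
The ideal $\fa$ contains a power of the ideal generated by the $t_\alpha$, $\alpha\in\fn$. By \ref{KN} and \eqref{box}, for $a$ large the following holds: for each point $v$ and each finite $\lambda\le c\,v(\fa)$, some $L$ has $v(I_L^a)>2\lambda$.

We first make a general observation. Let $\Sigma'$ be affinoid perfectoid with pseudo-uniformizer $\xi$. Suppose given an $H$-torsor over $\Sigma'$ with an equivariant map to $Z$, on which $|Q_l|^c\le|\xi|$ for all $l$. The open sets $|I^a_L|\le|\xi|^2$ cover the torsor. The $g_L$ glue on them to an $H$-invariant section of $\cO^+/\xi^2$, which descends to $\Sigma'$. The $v$-cohomology group $H^1(\Sigma',\cO^+)$ is almost zero \cite[Proposition 8.8]{Sc2}, hence killed by $\xi$. So there is $g'\in\cO(\Sigma')$ with
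\begin{equation}\label{glue}
|g'-g_L|\le|\xi|\quad\text{wherever }|I_L^a|\le|\xi|^2,
\end{equation}
and we can take $g'$ in any dense subring.

Apply this first to the domain $|Q_l|^c\le|\xi|$, $|z_i|^\nu\le|\xi|$ in the base change of $Z$ to $k((\xi^{1/p^\infty}))$, with the trivial torsor. We can take for $g'$ a finite sum $\sum_{r\in\Z[1/p]}g'_r\xi^r$ with $g'_r\in R$. Put $g=g'_0$. Let $v$ be a point with $v(\fm)<\infty$, and extend it by the Gauss valuation with $v(\xi)=\min(c\,v(\fa),\nu\,v(\fm))$. We obtain a point of the domain, and $v(g-g_L)\ge v(g'-g_L)$. So \eqref{glue} gives \eqref{ap1} for some $L$ with $v(I_L^a)\ge2v(\xi)$, and the congruences between the $g_L$ give it for all $L$. The only other point is the origin, where \eqref{ap1} follows from the case $v=\ord$.

Next apply the observation to $\tilde\Sigma\to\Sigma$ and $\xi=Q_0^c$, with $g'=A/Q_0^j$. We get $v(Q_0^jg_L-A)\ge(j+c)v(\fa)$ when $v(\fa)=v(Q_0)<\infty$ and $v(I^a_L)\ge2c\,v(\fa)$. Hence $v(Q_0)>1$ on the compact set of points with
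\[
v(\fa)=1,\qquad v(I^a_{L_0})\ge2c,\qquad v(Q_0^jg_{L_0}-A)\le j+c-1,
\]
and so $v(Q_0)\ge1+\varepsilon$ there, for some $\varepsilon>0$. Replace $(j,A)$ by $(j+j',Q_0^{j'}A)$, where $j'\varepsilon\ge j+c$. Using $H$-equivariance we now have
\[
v(Q_0^jg_L-A)\ge(j+c-1)v(\fa)\quad\text{whenever }v(I_L^a)\ge2c\,v(\fa)\text{ and }v(\fa)<\infty .
\]
Such an $L$ exists at each point with $v(\fa)<\infty$, so \eqref{ap1} gives \eqref{ap2} there. If $v(\fa)=\infty$, then \eqref{ap2} holds because $Q_0$ divides $A$.
\end{proof}

\section{Poincar\'e series}\label{series}

\subsection{}\label{norms}
Let $Z_*$ be the product of the first row of $X$ and the last $m^2$ rows of $Y$, and $R_*=\cO(Z_*)$. As $n\ge m^2+2$, this ring is contained in both $R_1$ and $R_2$.

We construct elements of $R_*$ by taking norms. For a coordinate $z$ on $\bG$ and $\ell\in F^m$, let $z(\ell)\in R_*$ be the value of $z$ on the first row of $x(\ell)$. It has order $1$ if $\ell$ is primitive, that is, lies in $L_0-\varpi L_0$. For a compact open set $\fc$ of primitive vectors put
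\[
\Delta_{z,\fc}=\lim_{r\to\infty}\ \prod_{\ell\in\fc/\varpi^rL_0}z(\ell)^{q^{-rm}} .
\]
If $\ell\equiv\ell'$ modulo $\varpi^rL_0$, then $z(\ell)-z(\ell')$ has order at least $q^{h\lfloor r/d\rfloor}$. So the products for $r$ and $r+1$ differ by an element of order at least $q^{h\lfloor r/d\rfloor-(r+1)m}$. This tends to infinity because $md<h$. Thus the limit exists and does not depend on the representatives, and $\gamma\Delta_{z,\fc}=\Delta_{z,\gamma\fc}$ for $\gamma\in H_0$. Fix one $z$, and write $\Delta$ for $\Delta_{z,\fc}$ when $\fc$ is the set of all primitive vectors. It has order $1-q^{-m}$.

Let $(e_i)$ be the standard basis of $L_0$. A lattice has \textbf{type} $\lambda=(\lambda_1\ge\dots\ge\lambda_m)$ if it is $H_0$-conjugate to $\bigoplus\varpi^{-\lambda_i}\fo e_i$. Put $|\lambda|=\max|\lambda_i|$.

\begin{lem}
(i) There is $c>0$ such that $v(\Delta)\ge c\,q^{(h/d-m)\lambda_1+\sum\lambda_i}\,v(I^0_L)$ for all points $v$ and all $L$ of type $\lambda$.

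(ii) There are arbitrarily small open subgroups $J\subset H_0$ such that each $\gamma\in H-J$ moves some element of $R_*^J$.
\end{lem}

\begin{proof}
(i) The primitive vectors in $\varpi^{\lambda_1}L$ have volume at least $(1-q^{-1})q^{\sum\lambda_i-m\lambda_1}$. For each of them $v(z(\ell))\ge q^{h\lfloor\lambda_1/d\rfloor}v(I_L^0)$, since $\varpi^d$ is the Frobenius.

(ii) Suppose that a diagonal matrix $\gamma\ne1$, whose entries are powers of $\varpi$, fixes $\Delta$. Apply (i) to $v=\ord\circ\gamma^{-r}$ and $L=\gamma^rL_0$. Both $v(\Delta)$ and $v(I^0_L)$ are independent of $r$. But the exponent tends to $+\infty$ when $r$ tends to infinity with a sign making $\sum\lambda_i\ge0$, a contradiction. By the Cartan decomposition, the stabilizer of $\Delta$ in $H$ is therefore $H_0$.

Let $J$ be the stabilizer in $H_0$ of all the $\Delta_{z,e_i+\varpi^rL_0}$. It is open and has the required property. The $q^{rm}$-th power of $\Delta_{z,e_i+\varpi^rL_0}$ tends to $z(e_i)$, and $H_0$ acts faithfully on the first row, so $J$ tends to $\{1\}$ as $r\to\infty$.
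\end{proof}

\subsection{}\label{cutoff}
The next result is responsible for convergence.

\begin{prop}
For each $a$ there are non-zero $f_\rho\in R_*$, $\rho\ge0$, such that $f_\rho\in I^a_L$ whenever $\dist(L,L_0)=\rho$, and $\sum_\rho\ord f_\rho<\infty$.
\end{prop}

\begin{proof}
The lattices at distance $\rho$ have types $\lambda$ with $|\lambda|\ge\rho$, and the number of these types is polynomial in $\rho$. So it suffices to find, for each $\lambda$, a non-zero element of order $O(q^{-\varepsilon|\lambda|})$ lying in $I_L^a$ for all $L$ of type $\lambda$, with $\varepsilon>0$ fixed.

Suppose $\sum\lambda_i\ge-|\lambda|/2md$. Then $\lambda_1\ge|\lambda|/m$: either $|\lambda|=\lambda_1$, or $(m-1)\lambda_1\ge\sum\lambda_i+|\lambda|$. As $h/d-m\ge1/d$, the exponent in \ref{norms} Lemma (i) is at least $|\lambda|/2md$. By \ref{points} Lemma, a suitable $p$-power root of $\Delta$ will do.

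Suppose $\sum\lambda_i<-|\lambda|/2md$. We argue as in Siegel's lemma, using the coordinates $z_1,\dots,z_e$ on the $m^2$ rows of $Y$. For $r$ large, $I^a_L$ meets $k[[z_i^{1/p^r}]]$ in an ideal of colength $O(p^{re}q^{hm^2\sum\lambda_i})$. There are $O(q^{m^2|\lambda|/2})$ lattices of type $\lambda$. So the intersection of these ideals has colength $O(p^{re}q^{-\varepsilon'|\lambda|})$, where $\varepsilon'=\frac{m^2}2(\frac h{md}-1)>0$. There are at least $(\eta p^r)^e$ monomials with all exponents less than $\eta$. Hence, for some $\eta=O(q^{-\varepsilon'|\lambda|/e})$, a non-zero combination of them lies in the intersection.
\end{proof}

\subsection{}\label{metric}
Let $\tau$ be a representation of $H$ and $M=\omega\otimes_k\tau$. The group $H$ acts diagonally and $G$ acts on $\omega$. For $i\in\{1,2,*\}$ and $u\in M$ put
\[
\delta_i(u)=\inf\{\ord f\mid f\in R_i,\ fu=0\}.
\]
Then $\delta_i(u+u')\le\delta_i(u)+\delta_i(u')$, and $\delta_i(fu)\le\delta_i(u)\le\delta_i(fu)+\ord f$ for $f\in R_i$. Also $\delta_1,\delta_2\le\delta_*$. By \ref{module} Lemma (i), each $\delta_i$ defines a metric.

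From now on $R=R_1$ and $\delta=\delta_1$, and $\hat M$ is the completion of $M$ for $\delta$. It is an $R$-module. The groups $H$ and $P_1$ act on it, since an element of $H$ or of the Levi subgroup changes $\ord$ by a bounded factor.

By \ref{cutoff}, any family $(u_L)$ in $M$ with $I^a_Lu_L=0$, for a fixed $a$, is unconditionally summable, and its partial sums are even Cauchy for $\delta_*$. For an open subgroup $J\subset H_0$ and $u\in M^J$ we can therefore put
\[
[u]_J=\sum_{\gamma\in H/J}\gamma u\in\hat M .
\]
For $u\in M^{H_0}$ we write $[u]=[u]_{H_0}$, $u_{\gamma L_0}=\gamma u$, and $u_\rho=\sum_{\dist(L,L_0)\le\rho}u_L$. Thus $[u]=\lim u_\rho$.

\medskip\noindent\textbf{Definition}
$\Theta(\tau)=\{[u]\mid u\in M^{H_0}\}$. Taking traces, we see that it contains all the $[u]_J$.

\subsection{}\label{nonzero}
These series do not all vanish.

\begin{prop}
Let $J$ be as in \ref{norms} Lemma (ii), and $u\in M^J$ non-zero. Then $[fu]_J\ne0$ for some $f\in R^J$.
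\end{prop}

\begin{proof}
We adapt the proof of the linear independence of field automorphisms. Let $\Xi\subset H/J$ be a finite set of cosets, containing the trivial one. For each other $\gamma\in\Xi$ choose $f_\gamma\in R^J$ with $\gamma f_\gamma\ne f_\gamma$, and write
\[
\prod_{\gamma}(1\otimes f_\gamma-\gamma f_\gamma\otimes1)^{1/p^r}=\sum_ig_i\otimes f'_i\in R\otimes R^J .
\]
Put $c_\gamma=\sum_ig_i\,\gamma f'_i$ for $\gamma\in H/J$. Then $c_\gamma=0$ for the non-trivial $\gamma\in\Xi$, while $c_1\ne0$ and $\ord c_1\to0$ as $r\to\infty$. If all the $[f'_iu]_J$ vanish, then $c_1u=-\sum_{\gamma\notin\Xi}c_\gamma\,\gamma u$. By \ref{cutoff}, $\delta$ of the right side tends to $0$ as $\Xi$ grows, uniformly in $r$. So $\delta(u)=0$, a contradiction.
\end{proof}

\subsection{}\label{action}
The metric $\delta$ is adapted to $P_1$ only. Nevertheless all of $G$ acts on $\Theta(\tau)$.

\begin{prop}
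The kernel of $u\mapsto[u]$ on $M^{H_0}$ is stable under $G$.
\end{prop}

\begin{proof}
Let $\mathcal N_i$ be the set of $u\in M^{H_0}$ with $\delta_i(u_\rho)\to0$. The kernel is $\mathcal N_1$. For $b=1,2$ the space $\mathcal N_b$ is stable under $P_b$ and contains $\mathcal N_*$. As $P_1$ and $P_2$ generate $G$, it suffices to prove $\mathcal N_b\subset\mathcal N_*$.

Let $u\in\mathcal N_b$ and $\varepsilon>0$. Take any $\rho_0$ so large that $\delta_*(u_\rho-u_{\rho_0})<\varepsilon$ for all $\rho\ge\rho_0$. For each such $\rho$ there are $f\in R_*$ and $f'\in R_b$ with $f'fu_{\rho_0}=0$, where $\ord f<\varepsilon$ and $\ord f'$ tends to $0$ as $\rho\to\infty$. We may assume that $f'$ is a finite sum of monomials.

Let $z'$ denote the coordinates on $Z_b$ which are not coordinates on $Z_*$. With the notation of the proof of \ref{module} Lemma, choose $j$ with $u_{\rho_0}\in\omega_j\otimes\tau$, and put $\eta=q^{-hj}$. Write $f'=\sum_\beta z'^\beta f'_\beta$, where the entries of $\beta$ lie in $[0,\eta)$ and the exponents of $z'$ in $f'_\beta$ are multiples of $\eta$. The tensor product formula of \ref{models} Lemma (i) shows that each $f'_\beta$ kills $fu_{\rho_0}$.

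Once $\ord f'<\eta$, some $f'_\beta$ is congruent modulo $(z'^\eta)$ to an element $f''\in R_*$ with $\ord f''\le\ord f'$. Choose $r$, independent of $\rho$, such that the $z'^{\eta p^r}$ kill $u_{\rho_0}$. Then $f''^{p^r}fu_{\rho_0}=0$. Letting $\rho\to\infty$ we get $\delta_*(u_{\rho_0})\le\varepsilon$.
\end{proof}

So $\Theta$ is an additive functor from representations of $H$ to representations of $G$. The action of $P_1$ on $\Theta(\tau)$ is the one coming from $\hat M$; in particular $k[N_1]$ acts through $R$.

\section{Admissibility}\label{adm}

\subsection{}\label{complex}
In this chapter $\tau$ is admissible, and we prove Theorem \ref{T3}. For a representation $W$ of $H$, let $\Ch_i(W)$ be the space of $H$-equivariant functions from the $i$-simplices of $\cB$ to $W$. These form a chain complex. Choose an injective resolution $\tau\to\tau^\bullet$; it remains injective over compact open subgroups. For a bounded complex $U$ of smooth $k$-representations of $K_2\times H$, let $\mathcal T(U)$ be the total complex of $\Ch_\bullet(U\otimes\tau^\bullet)$, with $\Ch_i$ in degree $-i$. The functor $\mathcal T$ is exact and commutes with filtered colimits. Put $\mathsf H^j(U)=H^j(K_2,\mathcal T(U))$.

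\begin{lem}
If $\mathsf H^j(\omega)$ is finite-dimensional for all $j$, then $\Theta(\tau)$ is admissible.
\end{lem}

\begin{proof}
The lowest cohomology group of $\mathcal T(\omega)$ has finite-dimensional $K_2$-invariants, so it is admissible and has finite-dimensional cohomology. Truncating it away and repeating, we see that $H^0\mathcal T(\omega)$ is admissible.

An element $u\in M^{H_0}$ gives the $0$-cocycle $(u_L)$. If that is a coboundary, then $(u_L)$ is the boundary of an equivariant $1$-chain $c$ with values in $\omega\otimes\tau^0$. So $u_\rho$ is a signed sum of the values of $c$ on edges having a vertex $L$ at distance $\rho$ from $L_0$. By equivariance these values are killed by $I^a_L$ for a fixed $a$. Hence $f_\rho u_\rho=0$, and $[u]=0$. Thus $\Theta(\tau)$ is a subquotient of $H^0\mathcal T(\omega)$.
\end{proof}

\subsection{}\label{finite}
For $a\ge1$ and a simplex $\sigma=(L_1\subset\dots\subset L_i)$ put $\omega^a_\sigma=\omega(p^{-a}X_{L_i}/p^aX_{L_1})$. This is a coefficient system on $\cB$. Let $U^a=C_\bullet(\cB,\omega^a)$ be its complex of finite chains. The union of the $U^a$ is a resolution of $\omega$, so $\mathsf H^j(\omega)=\varinjlim_a\mathsf H^j(U^a)$.

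\begin{lem}
$\mathsf H^j(U^a)$ is finite-dimensional.
\end{lem}

\begin{proof}
The terms of $U^a$ are finite sums of representations compactly induced from $\omega^a_\sigma$ on a stabilizer $H_\sigma$. As $\omega^a_\sigma\otimes\tau$ is admissible over $H_\sigma$, its injective resolution $\omega_\sigma^a\otimes\tau^\bullet$ is homotopy equivalent to one whose terms are finite sums of copies of $C^\infty(H_\sigma,C)$. The complex $\Ch_\bullet(C_c^\infty(H,C))$ is that of finite chains on $\cB$, with homology $C$. So each cohomology group of $\mathcal T(U^a)$ is finite-dimensional.
\end{proof}

It remains to show that $\mathsf H^j(U^a)\to\mathsf H^j(\omega)$ is surjective for large $a$.

\subsection{}\label{nil}
Say that a sequence of maps is \textbf{$\kappa$-nil} if any $\kappa$ consecutive maps have composite zero. If a sequence has a filtration of length $e$ with $\kappa$-nil graded pieces, it is $e\kappa$-nil. This applies to long exact sequences and to spectral sequences. Below, \textbf{nil} means $\kappa$-nil for some $\kappa$ depending only on $F,D,m,n$, and in \ref{end} also on the cohomological degree.

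\begin{lem}
Let $S$ be a regular local ring of characteristic $p$ and dimension $e$. Let $E_0\leftarrow E_1\leftarrow\dots\leftarrow E_{2e+2}$ be maps of perfect complexes. Suppose that each is zero on cohomology after derived base change to any valuation ring $V$ with $S\subset V\subset\mathrm{Frac}\,S$. Then their composite is zero.
\end{lem}

\begin{proof}
A perfect complex over $V$ is the sum of its shifted cohomology modules, which have projective dimension at most $1$. So the $e+1$ maps $E_{2i+2}\to E_{2i}$ become zero over $V$, hence over a finitely generated $S$-subalgebra of $V$. The Zariski--Riemann space is quasi-compact, so there is a projective birational $\mathcal Y\to\mathrm{Spec}\,S$ on which all these maps are locally zero.

The induced maps between the complexes $R\mathcal Hom(E_{2e+2},E_{2i})$ on $\mathcal Y$ are zero on cohomology sheaves. As $\dim\mathcal Y\le e$, their composite is zero on hypercohomology. Hence $E_{2e+2}\to E_0\otimes^L_SR\Gamma(\mathcal Y,\cO)$ is zero. Finally $S\to R\Gamma(\mathcal Y,\cO)$ has a left inverse in the derived category, since regular rings of characteristic $p$ are derived splinters \cite{Bh}.
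\end{proof}

\subsection{}\label{local}
Fix integers $w,\ell\ge1$ and a simplex $\sigma$. Let $\cB_i(\sigma)$ be the full subcomplex on the lattices at distance at most $1+iw$ from all vertices of $\sigma$. It is a non-empty interval. Put
\[
U_i(\sigma)=C_\bullet(\cB_i(\sigma),\ \omega^{a+i}/\omega^{a+i-w})\quad(0\le i\le\ell),\qquad r=a+\ell+\ell w+2 .
\]
If $L_\sigma$ is a vertex of $\sigma$, all the spaces $\omega^{a+i}_{\sigma'}$ involved lie in $\omega^{r-1}_{L_\sigma}$, on which $K_{2r-1}$ acts trivially. In particular $K_r$ acts through the abelian group $\bar K=K_r/K_{2r}$.

\begin{prop}
If $a$ is large enough in terms of $w$ and $\ell$, the sequence of hypercohomology groups $H^*(\bar K,U_i(\sigma))$, $0\le i\le\ell$, is nil.
\end{prop}

\begin{proof}
\emph{Step 1: passage to Koszul complexes.} Let $S=S_{L_\sigma}$, as in \ref{models}. We use the ideals $I^c_L$ for $Z=X\times Y$. For $a$ large, those which occur come from ideals of $S$, denoted in the same way. For a simplex $\sigma'$ put $I^c_{\sigma'}=\sum_{L\in\sigma'}I^c_L$. This is the ideal of the kernel of an isogeny, so it is generated by a regular sequence. We have $I_{\sigma'}^{c+1}\subset(I_{\sigma'}^c)^2$, and $\omega^c_{\sigma'}$ is the part of $\omega$ killed by $I^c_{\sigma'}$.

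Let $(\alpha_l)$ be a $\Z_p$-basis of $\fg$. The elements $\gamma_l=(1+p^r\alpha_l)^{-1}$ form a basis of $\bar K$ over $\Z/p^r$. By \ref{models} Lemma (ii), $\gamma_l-1$ acts as an element $t_l\in S$ congruent to $t_{p^r\alpha_l}$ modulo $I^{r-1}_{L_\sigma}$. The norm elements $(\gamma_l-1)^{p^r-1}$ act as zero. Using the tensor product of the periodic resolutions of cyclic groups, we see that $H^*(\bar K,U_i(\sigma))$ is functorially a direct sum of shifts of the Koszul cohomology for the $t_l$.

By Matlis duality and \ref{nil} Lemma, it is enough to prove that $H^*(E_i\otimes_S^LV)$ is nil for every $V$, where
\[
E_i=\Kos(t)\otimes_SC^\bullet(\cB_i(\sigma),\ I^{a+i-w}/I^{a+i}).
\]
We may assume that $V$ dominates $S$, as otherwise $E_i\otimes^L_SV=0$.

\emph{Step 2: removal of the higher Tor groups.} The complex $E_i\otimes_S^LV$ maps to
\[
\bar E_i=\Kos(t)\otimes_SC^\bullet(\cB_i(\sigma),\ I^{a+i-w}V/I^{a+i}V).
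\]
The cone has a filtration of bounded length whose graded pieces are sums of shifts of modules $\Tor_j^S(S/I^c_{\sigma'},V)$ with $j\ge1$. The transition maps are zero on these modules. Indeed, the comparison map between the Koszul resolutions of $S/I_{\sigma'}^{c+1}$ and $S/I^c_{\sigma'}$ has entries in $I^c_{\sigma'}$ in positive degrees. Over $V$ it therefore sends a cycle to $\xi$ times a cycle, where $\xi V=I^c_{\sigma'}V$, and $\xi$ kills the homology. So it suffices to prove that $\bar E_{i+1}\to\bar E_i$ is zero on cohomology.

\emph{Step 3: convexity.} Filter $C^\bullet(\cB_i(\sigma),I^cV)$ by the finitely many ideals $\xi V$ which occur in it. The graded piece at $\xi V$ is the cochain complex, with constant coefficients, of $\cB_i(\sigma)$ relative to the full subcomplex on the $L$ with $I^c_LV\subsetneq\xi V$. By \eqref{box} that subcomplex is empty or an interval. So by \ref{building} the complex is a resolution of the principal ideal
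\[
J^c_i=\bigcap_{L\in\cB_i(\sigma)}I^c_LV .
\]
Put $c=a+i$. We must show that
\begin{equation}\label{trans}
J_{i+1}^{c+1-w}/J_{i+1}^{c+1}\longrightarrow J_i^{c-w}/J_i^c
\end{equation}
is zero on Koszul homology.

\emph{Step 4: conclusion.} Suppose $J_i^{c-w}\subset t_lV$ for some $l$. By \eqref{box} we have $J_{i+1}^{c+1-w}\subset t_lJ_i^{c-w}$ and $J_{i+1}^{c+1}\subset t_lJ_i^c$. So \eqref{trans} is $t_l$ times a linear map, and we are done.

Otherwise all the $t_l$ lie in $J_i^{c-w}$. The formula $v(f)=\sup\{e/e'\mid f^{e'}\in\fm_S^eV\}$ defines a semivaluation on $S$, hence a point of $X\times Y$. Put $\lambda=v(J_i^c)$, and choose $L_1\in\cB_i(\sigma)$ with $v(I^c_{L_1})=\lambda$. By \eqref{box}, $v(t_\alpha)\ge\lambda/e_0^w$ for $\alpha\in p^r\fg$. So $v(t_\alpha)\ge\lambda$ for $\alpha\in p^{r+r'}\fg$, where $p^{r'}\ge e_0^w$. For $a$ large we have $\lceil(r+r')/2\rceil+c_0\le a-w$, and then \ref{KN} gives a lattice $L_2$ with $v(I_{L_2}^{c-w})\ge\lambda$. Put
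\[
L=p^wL_1+(L_2\cap p^{-w}L_1).
\]
This lattice is at distance at most $w$ from $L_1$, so it lies in $\cB_{i+1}(\sigma)$. We have $v(I_L^{c-w})\ge\lambda$: the condition on $x$ holds for $p^wL_1+L_2\supset L$, and the condition on $y$ holds for $L_2\cap p^{-w}L_1\subset L$. Hence $v(J_{i+1}^{c+1-w})\ge2\lambda>v(J_i^c)$, and \eqref{trans} is zero.
\end{proof}

\subsection{}\label{end}
We finish the proof of Theorem \ref{T3}. Put $U_i=U^{a+i}/U^{a+i-w}$. The relation $\sigma'\subset\cB_i(\sigma)$ is symmetric and the $\cB_i(\sigma')$ are contractible. So the total complex of $\bigoplus_\sigma U_i(\sigma)$, with the simplicial boundary in $\sigma$, is quasi-isomorphic to $U_i$. Filtering by $\dim\sigma$, we deduce from \ref{local} that $H^*(\bar K,U_i)$ is nil.

We have $R\Gamma(K_{2r},U_i)=R\Gamma(K_{2r},k)\otimes U_i$. As $K_{2r}$ is uniform and $\bar K$ is a $p$-group, the first factor is an iterated extension of $2^{\dim G}$ shifts of the trivial representation of $\bar K$. So $H^*(K_r,U_i)$ is nil. By the Hochschild--Serre spectral sequences for $K_r\subset K_2\subset K_2\times H_\sigma$, the sequence $H^j(K_2\times H_\sigma,U_i\otimes\tau)$ is nil for each $j$. These groups, for finitely many $\sigma$, form the first page of a spectral sequence converging to $\mathsf H^*(U_i)$.

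Thus for each $j$ there is $\kappa$, \emph{independent of $w$}, such that $\mathsf H^j(U_0)\to\mathsf H^j(U_\kappa)$ is zero for all large $a$. Take $w=\kappa+1$. Then $\mathsf H^j(U^a)\to\mathsf H^j(U^{a+\kappa}/U^{a-1})$ is zero, so $\mathsf H^j(U^a)$ and $\mathsf H^j(U^{a-1})$ have the same image in $\mathsf H^j(\omega)$ for all large $a$. We conclude by \ref{finite} and \ref{complex}. \qed

\section{Subrepresentations of $\Theta(\tau)$}\label{sub}

\subsection{}\label{taupi}
We return to $Z=Z_1$, $R=R_1$ and $N=N_1$. Let $\pi$ be a subrepresentation of $\Theta(\tau)$. Let $M_\pi$ be the set of $u\in M$ with the following property: there are an open ideal $I$ killing $u$, and an open subgroup $J_0\subset H_0$ fixing $u$ and stabilizing $I$, such that
\[
[fu]_J\in\pi\quad\text{for all open }J\subset J_0\text{ and all }f\in(R/I)^J .
\]
This property persists when $I$ and $J_0$ are made smaller, and any element of $R/I$ has open stabilizer. It follows that $M_\pi$ is an $R$-submodule and a $C$-subspace of $M$, stable under $H$ and $\phi^{\pm1}$. By \ref{module} Lemma (iii),
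\[
M_\pi=\omega\otimes\tau_\pi
\]
for a subrepresentation $\tau_\pi$ of $\tau$. From the definition,
\begin{equation}\label{cap}
\tau_{\pi\cap\pi'}=\tau_\pi\cap\tau_{\pi'},\qquad \tau_{\Theta(\tau')}\supset\tau'\ \text{ for }\tau'\subset\tau .
\end{equation}

\subsection{}\label{small}
Take $Q_0,\dots,Q_s$ as in \ref{chart}. The ideal $(Q_1,\dots,Q_s)$ of $k[[\fn]]$ contains the $c_1$-th power of the maximal ideal, for some $c_1$. Choose $e\ge2$ with $p^e\ge3c_1$, put $K=K_e$, and replace each $Q_l$ by $Q_l^{p^e}\in k[K\cap N]$. Let $\bar P$ be the parabolic subgroup opposite to $P_1$, so that $K=(K\cap N)(K\cap\bar P)$.

In the Iwasawa algebra $C[[K]]$, let $\fA'$ be the two-sided ideal generated by $Q_1,\dots,Q_s$ and by the elements $\gamma-1$, for $\gamma$ in a finite set of topological generators of $K\cap\bar P$. Let $\fA$ be generated by $\fA'$ and $Q_0$. Both contain the $c_1$-th power of the maximal ideal. Since $[K,K]\subset K^{p^e}$, all commutators lie in $\fA'^3$. So the graded rings for the $\fA$-adic and $\fA'$-adic filtrations are commutative, and generated over their degree $0$ part by the symbols of the listed generators.

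\medskip\noindent\textbf{Definition}
An admissible representation $\pi$ of $G$ is \textbf{small} if $Q_0^j\,\pi[\fA^{j+1}]=0$ for some $j$, and \textbf{large} otherwise. Here $\pi[\fb]$ is the part of $\pi$ killed by $\fb$.

\begin{lem}
(i) Small representations are stable under subquotients and extensions, and finite-dimensional ones are small.

(ii) If $\pi$ is small, there is $j_0$ such that $Q_0^{i+j_0}\pi[\fA'^i]=0$ for all $i$.
\end{lem}

\begin{proof}
The dual $\pi^\vee$ is a finitely generated right module, and $\pi$ is small exactly when the symbol of $Q_0$ is nilpotent on $\gr_\fA\pi^\vee$. The $\fA$-adic filtration is complete with noetherian graded ring. So good filtrations induce good filtrations on submodules and quotients, and two good filtrations agree up to a bounded shift \cite[Chapter II]{LvO}. Nilpotence of the symbol is unaffected by bounded shifts, and (i) follows.

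If the $j_0$-th power of the symbol acts as zero, then $\pi^\vee\fA^l\subset\pi^\vee\fA'^i+\pi^\vee\fA^{l+1}$ for $l\ge i+j_0$. As $\fA'^i$ is open, we get $\pi^\vee\fA^{i+j_0}\subset\pi^\vee\fA'^i$, whence (ii).
\end{proof}

In particular (iii) implies (i) in Theorem \ref{T4}.

\subsection{}
We prove that (ii) implies (iii). Let $\fa'=(Q_1,\dots,Q_s)R$. By \ref{chart} Proposition (i) there are integers $i\geq1$ and $j>i+s$ with $v_0(Q_0^j)<v_0(\fa'^i)$. Then $Q_0^j\notin\fa'^i+\fm^\nu$ for large $\nu$. As $\tau_\pi\neq0$, \ref{module} Lemma (ii) gives $u\in M_\pi$ with $\fa'^iu=0$ and $Q_0^ju\ne0$. Applying \ref{nonzero} to $Q_0^ju$, we find $w=[fu]_J\in\pi$ with
\[
\fa'^iw=0,\qquad Q_0^jw\ne0 .
\]
We claim that $w$ generates a large representation.

Put $w_r=\phi^rw$ for $r\ge0$. It is not killed by $Q_0^{jq^{hr}}$, but it is killed by all monomials of degree $(i+s)q^{hr}$ in $Q_1,\dots,Q_s$. Since $\phi^{-r}(K\cap\bar P)\phi^r\subset K\cap\bar P$, it is also killed by the $c_2$-th power of the augmentation ideal of $K\cap\bar P$, with $c_2$ independent of $r$. By commutativity, the $\fA'$-adic graded module of $C[[K]]w_r$ vanishes in degree $(i+s)q^{hr}+c_2$. By Nakayama's lemma, that power of $\fA'$ kills $w_r$. If the claim were false, \ref{small} Lemma (ii) would give $jq^{hr}<(i+s)q^{hr}+c_2+j_0$ for all $r$, which is impossible.

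\subsection{}
We prove that (i) implies (ii). Let $\pi$ be large. The subspaces $Q_0^j\pi[\fA^{j+1}]$ of the finite-dimensional space $\pi[\fA]$ are non-zero and decrease with $j$. So they have a non-zero vector $[u]$ in common, with $u\in M^{H_0}$.

Choose $a_1\ge0$ with $I_{L_0}^{a_1}u=0$. As $\fa\subset I_L^0$, we can choose $c\ge\dim Z+2$ such that $c\,v(\fa)\ge(1+\dim Z)v(I_L^{a_1})$ for all $v$ and $L$. Then choose $a$ as in \ref{approx}, so large that also $v(I_L^a)\ge(1+\dim Z)v(I_L^{a_1})$.

\begin{lem}
For any family $(g_L)$ of level $a$, the sum $\sum_Lg_Lu_L$ lies in $\pi$.
\end{lem}

\begin{proof}
Take $j$ and $A\in k[N]$ as in \ref{approx}. There is $u'\in M^{H_0}$ with $[u']\in\pi$, $\fa^{j+1}[u']=0$ and $Q_0^j[u']=[u]$. We show that the sum equals $A[u']$.

Fix $\rho$, and take $g$ as in \ref{approx}, with $\nu$ large in terms of $\rho$. By \eqref{ap1} and \ref{points} Lemma, $g-g_L\in I_L^{a_1}$ whenever $\dist(L,L_0)\le\rho$. By \eqref{ap2} and the same lemma, applied to the sum of $\fa$ and a high power of $\fm$, the element $Q_0^jg-A$ is the sum of an element killing $u'_\rho$ and an element $\sum_{|\beta|=j+1}r_\beta Q^\beta$ of $\fa^{j+1}$. Therefore
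\[
Au'_\rho-\sum_{\dist(L,L_0)\le\rho}g_Lu_L=g\,(Q_0^ju'_\rho-u_\rho)-\sum_\beta r_\beta Q^\beta u'_\rho .
\]
The elements $g$ and $r_\beta$ depend on $\rho$. But $\delta$ of the right side is at most $\delta(Q_0^ju'_\rho-u_\rho)+\sum_\beta\delta(Q^\beta u'_\rho)$, which tends to $0$.
\end{proof}

Take the $f_\rho$ of \ref{cutoff} for this $a$. Since $\ord f_\rho\to0$ and $\delta(u_\rho)\to\delta([u])>0$, we can fix $\rho$ with $f_\rho u_\rho\ne0$. We show that $f_\rho u_\rho\in M_\pi$.

Put $I=I_{L_0}^{a+\rho}$, and let $J_0$ be the stabilizer in $H_0$ of $f_\rho$ modulo $I$. Let $J\subset J_0$ be open and $f\in(R/I)^J$. Put
\[
\Psi=\sum_{\gamma\in H_0/J}\gamma(ff_\rho)\in(R/I)^{H_0},\qquad \Psi_{\gamma L_0}=\gamma\Psi,\qquad g_L=\sum_{\dist(L,L')\le\rho}\Psi_{L'}\in R/I_L^a .
\]
We have $\Psi_{L'}\in I_L^a$ when $\dist(L,L')=\rho$. For two adjacent lattices, the terms occurring in only one of the two sums are all of this kind. So $(g_L)$ is a family of level $a$. Exchanging the order of summation, we get
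\[
[ff_\rho u_\rho]_J=[\Psi u_\rho]=\sum_Lg_Lu_L ,
\]
which lies in $\pi$ by the lemma. Hence $M_\pi\ne0$, and Theorem \ref{T4} is proved. \qed

\section{The lifting and its consequences}\label{cons}

\subsection{}
Let $\tau$ be irreducible and admissible. By Theorem \ref{T4}, a subrepresentation $\pi$ of $\Theta(\tau)$ is large if and only if $\tau_\pi=\tau$. By \eqref{cap}, $\Theta(\tau)$ is large, and so is the intersection of two large subrepresentations. As $\Theta(\tau)$ is artinian, it has a smallest large subrepresentation $\Theta_0(\tau)$.

By Theorem \ref{T4} (iii), $\Theta_0(\tau)$ is generated by one vector. Its proper subrepresentations are small, and so is any finite sum of them. Hence their sum $\Theta_1(\tau)$ is a proper subrepresentation.

\medskip\noindent\textbf{Definition}
$\theta(\tau)=\Theta_0(\tau)/\Theta_1(\tau)$.
\medskip

This representation is irreducible, admissible and large; in particular it is infinite-dimensional. It does not depend on the $Q_l$, because $\tau_\pi$ does not. Since $\omega$ is defined over $k$, the construction commutes with $\Aut(C/k)$. For $\zeta\in F^\times$ the element $(\zeta,\zeta)$ of $G\times H$ acts trivially on $X$. So the scalar $\zeta\in G$ acts on $\Theta(\tau)$ as $\zeta\in H$ acts on $\tau$. This proves Theorem \ref{T1} (iii).

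\subsection{}
Let $\tau$, $\tau'$ be irreducible, admissible and not isomorphic, and suppose $\theta(\tau)\simeq\theta(\tau')$. Let
\[
\pi\subset\Theta_0(\tau)\oplus\Theta_0(\tau')\subset\Theta(\tau\oplus\tau')
\]
be the inverse image of the graph of an isomorphism. It maps onto $\Theta_0(\tau)$, so it is large. By Theorem \ref{T4}, $(\tau\oplus\tau')_\pi$ is non-zero, so it contains one of the two summands, say $\tau$. By \eqref{cap} and Theorem \ref{T4}, $\pi\cap\Theta(\tau)$ is large. But that intersection is $\Theta_1(\tau)$, which is small. This contradiction proves Theorem \ref{T1} (ii).

\subsection{}
It remains to prove that $\theta(\tau)$ is supercuspidal. We compare two rates of growth. Let $N'$ be the unipotent radical of a maximal parabolic subgroup of $G$, and $\fn'$ a compact open subgroup of it. For a vector $w$ in a representation of $G$, let $d_r(w)$ be the dimension of the span of its translates by $p^{-r}\fn'$.

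In $\omega$ we have
\begin{equation}\label{growth}
d_r(w)=O\big(p^{\,r\,mnh[F:\Q_p]}\big).
\end{equation}
Indeed, we may assume $N'=N_b$ and $\fn'=\Hom_\fo(\bG^b,\bG^{n-b})$. Write $X_{L_0}=\Lambda_1\times\Lambda_2$. If $w\in\omega^a_{L_0}$, its translates lie in $\omega(\Lambda'/\Lambda)$ for $\Lambda'=p^{-a}\Lambda_1\times p^{-a-r}\Lambda_2$ and $\Lambda=p^{a+r}\Lambda_1\times p^a\Lambda_2$. That space has dimension $p^{(2a+r)mnh[F:\Q_p]}$. The bound \eqref{growth} passes to sums and subquotients, so it holds in $\theta(\tau)$.

Let $\pi$ be an infinite-dimensional irreducible admissible representation of $G$ which is not supercuspidal. By \cite[Theorem 3 and II.7 Remark 3]{AHHV} there is a proper parabolic subgroup $P$ such that $\pi$ is either induced from $P$, or the tensor product of the generalized Steinberg representation $\St_P^G$ with a representation trivial on unipotent subgroups. Let $\bar U$ be the unipotent radical opposite to $P$.

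We claim that $\pi$ contains $C_c^\infty(\bar U,C)$ as a representation of $\bar U$. In the first case, take functions supported in the open cell. In the second, we must see that $C_c^\infty(\bar U,C)\subset\Ind_P^G1$ injects into $\St^G_P$. A non-zero kernel would contain the characteristic function of a compact open subgroup of $\bar U$, since such subgroups are pro-$p$ and exhaust $\bar U$. That function generates $\Ind_P^G1$, whereas $\St_P^G\ne0$.

The group $\bar U$ contains some $N'$, and $\dim_{\Q_p}N'\ge(n-1)h^2[F:\Q_p]$. So $\pi$ has a vector $w$ for which $d_r(w)$ is at least a constant times $p^{\,r(n-1)h^2[F:\Q_p]}$. As $h\ge m+1$ and $n\ge m+2$, we have $(n-1)h>mn$, so \eqref{growth} fails in $\pi$. Thus $\theta(\tau)$ is supercuspidal, and Theorem \ref{T1} is proved. \qed

\subsection{}
Finally let $\mu$ be as in Theorem \ref{T2}. Let $\tau_\mu$ be the representation of $H$ induced from the character of the Borel subgroup whose $i$-th component is unramified and sends $\varpi$ to $\mu_i$. By \cite[VI.6]{AHHV} the $\tau_\mu$ are irreducible, admissible and pairwise non-isomorphic, and they have trivial central character. Put $\pi_\mu=\theta(\tau_\mu)$. The first assertion of Theorem \ref{T2} follows from Theorem \ref{T1}.

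If $\pi_\mu$ is defined over $E$, its class is fixed by $\Aut(C/Ek)$. By Theorem \ref{T1} (ii) and (iii), so is $\mu$. Hence the $\mu_i$ are algebraic over $E$. \qed

\end{document}
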